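# Gradient bounds for the heat semigroup imply boundedness of the Riesz transform on arbitrary manifolds and graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $2<q<p\le\infty$. We prove that the estimate $\|\nabla e^{-tL}\|_{p\to p}\le Kt^{-1/2}$ implies that the Riesz transform $\nabla L^{-1/2}$ is bounded on $L^q$, with norm depending only on $p,q,K$. This holds on every Riemannian manifold and on every locally finite weighted graph. It removes the volume doubling and Poincaré hypotheses from the characterizations of Auscher–Coulhon–Duong–Hofmann and Badr–Russ. The statement is false for $q=p$.

## 1. Introduction

Let $L\ge 0$ be the Laplacian of a Riemannian manifold. Strichartz [Str] asked for which $p$ the Riesz transform is bounded on $L^p$, that is,
$$\|\nabla u\|_p\le C\|L^{1/2}u\|_p. \tag{$R_p$}$$
The heat semigroup is analytic on $L^p$ for $1<p<\infty$ [St], so a necessary condition is
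$$\|\nabla e^{-tL}f\|_p\le Kt^{-1/2}\|f\|_p\qquad(t>0,\ f\in L^2\cap L^p). \tag{$G_p$}$$

### Previous results

For $1<p<2$ the problem was recently solved. Building on the obstacle method of Ouyang, Spector and Stockdale [OSS], Chen, Jiang, Li and Li [CJLL] proved $(R_p)$ on every complete manifold, as conjectured in [CD2]. Wang [W] proved the analogue on graphs.

For $p>2$, $(R_p)$ can fail [CD1], and the central question is whether $(G_p)$ is sufficient.

- Auscher, Coulhon, Duong and Hofmann [ACDH] proved that $(G_p)$ implies $(R_q)$ for $2<q<p$, assuming volume doubling and the scaled $L^2$ Poincaré inequality. Badr and Russ [BR] proved this on graphs under the corresponding hypotheses.
- Under the same hypotheses, Coulhon, Jiang, Koskela and Sikora [CJKS] reached $q=p<\infty$. Bernicot and Frey [BF] and Jiang [J] weakened or replaced the Poincaré inequality, but still assume doubling.
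- Without geometric hypotheses, $(G_p)$ was known to give multiplicative inequalities weaker than $(R_p)$ [CD2, O].
- Chen, Duong, Li and Yan [CDLY], extending Bakry's theorem [Ba], recently proved $(R_q)$ for all $2<q<\infty$ under the pointwise hypothesis $|\nabla e^{-tL}f|^2\le Ce^{-tL}|\nabla f|^2$. This hypothesis implies $(G_\infty)$.

The general question is recorded as open in [CO]. We answer it.

### New results

Local Dirichlet spaces are defined in Section 2. They include all weighted Riemannian manifolds, complete or not.

**Theorem A.** *Let $2<q<p\le\infty$. On any local Dirichlet space, $(G_p)$ implies $(R_q)$. The constant in $(R_q)$ depends only on $p$, $q$ and $K$.*

Now let $\Gamma$ be a countable, locally finite graph with weights $c_{xy}=c_{yx}\geq0$, where $c_{xy}>0$ exactly when $x\sim y$. Loops are allowed. Give $\Gamma$ the measure $\nu(x)=\sum_yc_{xy}>0$, and put
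$$Pf(x)=\frac1{\nu(x)}\sum_yc_{xy}f(y),\qquad \Delta=I-P,\qquad \|df\|_p^p=\frac12\sum_{x,y}c_{xy}|f(y)-f(x)|^p .$$
Also let $\|df\|_\infty=\sup_{x\sim y}|f(y)-f(x)|$. If $c_{xy}\ge\alpha\nu(x)$ on edges for some $\alpha>0$, as in [BR], then $\|df\|_p$ is comparable to the $L^p$ norm of the vertex gradient used there.

**Theorem B.** *Let $2<q<p\le\infty$. Suppose that $\|dP^n\|_{p\to p}\le Kn^{-1/2}$ for all $n\geq1$, or that $\|de^{-t\Delta}\|_{p\to p}\le Kt^{-1/2}$ for all $t>0$. Then*
$$\|df\|_q\le C(p,q,K)\,\|\Delta^{1/2}f\|_q\qquad(f\in L^q(\Gamma)).$$

Theorem A contains the theorem of [CDLY]. It also gives the following characterization.

**Corollary C.** *Let $M$ be a complete Riemannian manifold and $2<p_0\le\infty$. If one of the following holds for all $p\in(2,p_0)$, then so do the others:*

1. *$(R_p)$;*
2. *$(G_p)$;*
3. *$\|\nabla u\|_p^2\le C\|u\|_p\|Lu\|_p$ for all $u\in D(L)$ with $u,Lu\in L^p$;*
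4. *the Littlewood–Paley–Stein function $(\int_0^\infty|\nabla e^{-tL}f|^2dt)^{1/2}$ is bounded on $L^p$.*

*In that case $\|\nabla u\|_p\simeq\|L^{1/2}u\|_p$ on $C_c^\infty(M)$ for all $p_0'<p<p_0$.*

**Corollary D.** *On any Riemannian manifold, if $(G_p)$ holds for $0<t\le1$, then $\|\nabla u\|_q\le C\|(1+L)^{1/2}u\|_q$ for $2<q<p$.*

The next example has exponential volume growth and no spectral gap.

**Corollary E.** *On the switch–walk–switch Cayley graph of the lamplighter group $\mathbb Z_2\wr\mathbb Z$, the Riesz transform is bounded on $L^q$ for all $2<q<\infty$.*

Finally, the range $q<p$ in Theorem A is optimal.

**Proposition F.** *For each $2<p<\infty$ there is a complete weighted manifold on which $(G_p)$ holds and $(R_p)$ fails.*

### Idea of the proof

Let $N$ be the restricted weak type $(q,q)$ constant of a regularized Riesz transform. For $0\le f\le1$ we use the obstacle decomposition of [OSS, CJLL], but at a height $1-t$ just below the maximum of $f$. Formally,
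$$L^{-1/2}f=w+b,\qquad b\geq0,\qquad L^{1/2}w=1-t\ \text{ on }\{b>0\}.$$
In the restricted weak type inequality, $w$ costs a fraction $(1-t)^{q-1}$ of the cost of $f$, and $b$ costs a fraction of about $t$. Since $q>2$, these fractions add up to less than $1$. So $N$ is bounded as soon as $\nabla w$ and $\nabla b$ are large on essentially disjoint sets. This use of disjointness is in the spirit of the Christ–Kiselev lemma [CK].

The disjointness is Proposition 4.1, the main new ingredient. To prove it we replace balls by level sets of $b$ and $w$, and apply $(G_p)$ to nonlinear functions of $b$ and $w$. The dyadic truncations come from Maz'ya's method for Sobolev inequalities (see [BCLS]).

## 2. Setting

Functions are real-valued, and statements about them hold almost everywhere.

A *local Dirichlet space* consists of a $\sigma$-finite measure space $(X,\mu)$, a dense subspace $\mathcal F\subset L^2$, and a linear map $\nabla:\mathcal F\to L^2(X;H)$, where $H$ is a separable Hilbert space. We require three properties.

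- The form $\mathcal E(u,v)=\int\nabla u\cdot\nabla v\,d\mu$ is closed.
- For $u\in\mathcal F$, we have $\nabla u=0$ on each level set $\{u=c\}$.
- If $\phi$ is Lipschitz and piecewise $C^1$ with $\phi(0)=0$, then $\phi(u)\in\mathcal F$ and $\nabla\phi(u)=\phi'(u)\nabla u$.

On a weighted manifold we take $\mathcal F=W_0^{1,2}$ and trivialize the tangent bundle measurably.

By polarization, $\mathcal F_b=\mathcal F\cap L^\infty$ is an algebra on which the Leibniz rule holds. We extend $\nabla$ to $\mathbb R+\mathcal F$ by $\nabla1=0$. Let $L$ be the operator associated with $\mathcal E$, and set
$$S=L^{1/2},\qquad R_\rho=(1+\rho^2L)^{-1},\qquad \mathcal E_\rho(u,v)=\mathcal E(u,v)+\rho^{-2}\langle u,v\rangle .$$
Then $D(S)=\mathcal F$ and $\|Su\|_2=\|\nabla u\|_2$. Since $\mathcal E$ is a Dirichlet form, the operators $e^{-tL}$, $e^{-tS}$, $R_\rho$ and $\kappa(\kappa+S)^{-1}$, $\kappa>0$, preserve positivity and contract every $L^r$, $1\le r\le\infty$.

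The Riesz transform is the $L^2$ limit $\mathcal Rf=\lim_{\kappa\to0}\nabla(\kappa+S)^{-1}f$. It satisfies $\mathcal RSu=\nabla u$. The inequality $(R_q)$, for all $u\in\mathcal F$ with $Su\in L^q$, is equivalent to the $L^q$ boundedness of $\mathcal R$ on $L^2\cap L^q$.

For $h\in L^2$ and $z,\xi\in\mathcal F$ we have
$$\mathcal E_\rho(R_\rho h,\xi)=\rho^{-2}\langle h,\xi\rangle,\qquad \mathcal E_\rho(z-R_\rho z,\xi)=\mathcal E(z,\xi). \tag{2.1}$$
The spectral theorem gives
$$(\kappa+S)^{-1}=\frac2\pi\int_0^\infty R_\rho\,\frac{d\rho}{1+\kappa^2\rho^2},\qquad Su=\frac2\pi\int_0^\infty(I-R_\rho)u\,\frac{d\rho}{\rho^2}\quad(u\in D(L)). \tag{2.2}$$

Since $R_\rho=\int_0^\infty e^{-s}e^{-s\rho^2L}ds$, condition $(G_p)$ implies, after changing $K$,
$$\|\nabla R_\rho f\|_p\le K\rho^{-1}\|f\|_p\qquad(\rho>0,\ f\in L^2\cap L^p). \tag{2.3}$$
This always holds for $p=2$, so by interpolation it passes to all exponents between $2$ and $p$. Theorem A therefore follows from the next statement.

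**Theorem 2.1.** *If $2<q<p<\infty$ and (2.3) holds, then $(R_q)$ holds with a constant depending only on $p,q,K$.*

Until the end of Section 6 we assume these hypotheses, and $C$ denotes constants depending only on $p,q,K$. Put
$$\Psi(t)=\min(t^2,t^p)\qquad(t\geq0).$$
This function is superadditive, because $\Psi(t)/t$ increases. We say that a function $G\geq0$ *has size $m$* if $\mu\{G>t\}\le mt^{-q}$ for all $t>0$. Since $2<q<p$, the layer cake formula then gives
$$\int\Psi(G/\lambda)\,d\mu\le C\lambda^{-q}m\qquad(\lambda>0). \tag{2.4}$$
For a measurable set $Z$ define
$$\operatorname{cap}_\rho(Z)=\inf\big\{\|v\|_2^2+\rho^2\|\nabla v\|_2^2:\ v\in\mathcal F,\ |v|\geq1\text{ on }Z\big\}.$$

## 3. Three estimates

The first estimate uses (2.3) at all scales above $\rho_k$. This is what makes the bound independent of the measure of the supports.

**Lemma 3.1.** *Let $G$ have size $m$ and let $\lambda>0$. Suppose that $z_k\in\mathcal F$ and $\rho_k>0$, $k\in\mathbb Z$, satisfy $0\le z_k\le\lambda\rho_k$ and $\sum_k|\nabla z_k|\le G$. Then*
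$$\sum_k\|\nabla R_{\rho_k}z_k\|_p^p\le C\lambda^{p-q}m .$$

*Proof.* First let $z\in\mathcal F$ with $0\le z\le\lambda\rho$. Put $y=z-R_\rho z$ and $Y=|y|/\rho$, so that $Y\le\lambda$. Taking $\xi=|y|^{p-2}y$ in (2.1) gives
$$\int Y^p=(p-1)\int Y^{p-2}\big(\nabla z\cdot\nabla y-|\nabla y|^2\big)\le\frac p4\int Y^{p-2}|\nabla z|^2 .$$
The set $\{Y^2>p|\nabla z|^2\}$ contributes at most $\frac14\int Y^p$ to the right side. Elsewhere $Y\le\min(\lambda,\sqrt p\,|\nabla z|)$. Hence
$$\|\rho^{-1}(I-R_\rho)z\|_p^p\le C\lambda^p\int\Psi(|\nabla z|/\lambda). \tag{3.1}$$

Next, $R_\rho-R_{2\rho}=3R_{2\rho}(I-R_\rho)$, and $\|\nabla R_\rho z\|_2\to0$ as $\rho\to\infty$. Telescoping and using (2.3), we get
$$\|\nabla R_{\rho_k}z_k\|_p\le C\sum_{j\geq0}a_{jk},\qquad a_{jk}=\|(2^j\rho_k)^{-1}(I-R_{2^j\rho_k})z_k\|_p .$$
Apply (3.1) with $2^j\rho_k$ and $2^{-j}\lambda$ in place of $\rho$ and $\lambda$. Superadditivity and (2.4) give
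$$\sum_ka_{jk}^p\le C(2^{-j}\lambda)^p\int\Psi(2^jG/\lambda)\le C(2^{-j}\lambda)^{p-q}m .$$
Minkowski's inequality in $\ell^p$ completes the proof. ∎

The second estimate is a Caccioppoli inequality whose cutoff need not be Lipschitz.

**Lemma 3.2.** *Let $y\in\mathcal F_b$, $h\in L^1$ and $\chi\in\mathbb R+\mathcal F$ with $0\le\chi\le1$. Suppose that $|y|\le s$ on $\{\chi>0\}$ and that*
$$\mathcal E_\rho(y,\chi v)=\int h\chi v\qquad\text{for all }v\in\mathcal F_b .$$
*Put $Q=s^2\rho^{-2}\int\Psi(\rho|\nabla\chi|)+s\|h\|_1$. Then for $0<\tau\le1$,*
$$\int_{\{|y|\le\tau s\}}\chi^p\big(|\nabla y|^2+\rho^{-2}y^2\big)\le C\tau^{1/2}Q, \tag{3.2}$$
$$\operatorname{cap}_\rho\{\chi=1,\ |y|>\tau s\}\le C\rho^2(\tau s)^{-2}Q. \tag{3.3}$$

*Proof.* For $0\le\chi\le1$ and $t\geq0$,
$$p^2\chi^{p-2}t^2\le\tfrac12\chi^p+C\Psi(t). \tag{3.4}$$
Indeed, either $\chi^2\geq2p^2t^2$, or $\chi\le\min(1,\sqrt2\,pt)$.

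Let $\vartheta=\min(1,(\tau s/|y|)^{1/2})$. Then $\vartheta y$ is a Lipschitz function of $y$ with derivative at least $\vartheta/2$. Taking $v=\chi^{p-1}\vartheta y$, we obtain
$$\int\chi^p\vartheta\big(\tfrac12|\nabla y|^2+\rho^{-2}y^2\big)\le p\int\chi^{p-1}\vartheta|y||\nabla y||\nabla\chi|+\int\chi^p\vartheta|y||h| .$$
The first term on the right is at most
$$\tfrac14\int\chi^p\vartheta|\nabla y|^2+p^2\int\chi^{p-2}\vartheta y^2|\nabla\chi|^2 .$$
Use (3.4) with $t=\rho|\nabla\chi|$ and absorb terms. This gives
$$\int\chi^p\vartheta\big(|\nabla y|^2+\rho^{-2}y^2\big)\le C\int_{\{\chi>0\}}\Big(\rho^{-2}\vartheta y^2\,\Psi(\rho|\nabla\chi|)+\vartheta|y||h|\Big).$$
On $\{\chi>0\}$ we have $\vartheta|y|\le\tau^{1/2}s$, and on $\{|y|\le\tau s\}$ we have $\vartheta=1$. This proves (3.2).

By (3.2) with $\tau=1$ and (3.4), the function $u=\chi^{p/2}y$ satisfies $\mathcal E_\rho(u,u)\le CQ$. Using $u/(\tau s)$ in the definition of capacity gives (3.3). ∎

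The third estimate says that if $Sb$ is uniformly small, then $\nabla b$ is close to $\nabla R_\rho b$ on sets of controlled capacity.

**Lemma 3.3.** *Let $b\in\mathcal F$ with $\|Sb\|_\infty\le\delta$, and let $y=b-R_\rho b$. Then $\|y\|_\infty\le3\rho\delta$, and for every measurable $Z$,*
$$\int_Z|\nabla y|^2\le C\delta^2\operatorname{cap}_\rho(Z).$$

*Proof.* The operator $(I-R_r)R_\rho=(r/\rho)^2R_r(I-R_\rho)$ has norm at most $2\min(1,r^2/\rho^2)$ on $L^\infty$. By (2.2), $\|SR_\rho\|_{\infty\to\infty}\le8/(\pi\rho)$. Since $y=\rho^2SR_\rho(Sb)$, the first claim follows.

We next show that, if $\xi\in\mathcal F$ and $\mu\{\xi\ne0\}<\infty$, then
$$\|S\xi\|_1\le2\,\mu\{\xi\neq0\}^{1/2}\|\nabla\xi\|_2 . \tag{3.5}$$
Suppose first that $\xi\geq0$, and let $h_t=t^{-1}(\xi-e^{-tS}\xi)$. Then $\int h_t\geq0$, and $h_t\le0$ on $\{\xi=0\}$. Therefore
$$\|h_t\|_1\le2\int(h_t)_+\le2\mu\{\xi>0\}^{1/2}\|h_t\|_2 .$$
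As $t\to0$, $h_t\to S\xi$ in $L^2$, and Fatou's lemma gives (3.5). For general $\xi$, apply this to $\xi_+$ and $\xi_-$ and use Cauchy–Schwarz.

Let $v$ be admissible for $\operatorname{cap}_\rho(Z)$ and put $\zeta=\min(1,(2|v|-1)_+)$. Then $\zeta=1$ on $Z$, $|\nabla\zeta|\le2|\nabla v|$, and $V:=\mu\{\zeta>0\}\le4\|v\|_2^2$. By (2.1),
$$\mathcal E(y,\zeta^2y)\le\mathcal E(b,\zeta^2y)=\langle Sb,S(\zeta^2y)\rangle .$$
Write $I_1=\|\zeta\nabla y\|_2$ and $I_2=\|y\nabla\zeta\|_2$. By (3.5),
$$I_1^2-2I_1I_2\le2\delta V^{1/2}(I_1+2I_2).$$
Hence $I_1^2\le C(I_2^2+\delta^2V)\le C\delta^2(\rho^2\|\nabla v\|_2^2+\|v\|_2^2)$. ∎

## 4. Separation of gradients

**Proposition 4.1.** *For every $\kappa>0$ there is $\delta\in(0,1]$, depending only on $\kappa,p,q,K$, with the following property. Let $0\le b\in\mathcal F_b$, $w\in D(L)$ and $m>0$ satisfy*
$$G:=|\nabla b|+|\nabla w|\ \text{has size }m,\qquad\|Sb\|_\infty\le\delta,\qquad\int\Psi(b|Lw|)\le\delta m. \tag{4.1}$$
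*Then $\mu\{|\nabla b|>1,\ |\nabla w|>1\}\le\kappa m$.*

In the next two lemmas we assume (4.1) with an arbitrary $\delta\in(0,1]$. We write
$$B_k=\{2^k\le b<2^{k+1}\}\qquad(k\in\mathbb Z).$$
Lemma 4.2 shows that $\nabla w$ is small on $B_k$ outside a set of controlled capacity. Lemma 4.3 shows that $\nabla b$ is small on any such set.

**Lemma 4.2.** *For $0<\lambda\le1$ there are sets $Z_k\subset B_k$ such that*
$$\sum_k\operatorname{cap}_{2^k}(Z_k)\le C_\lambda m,\qquad\sum_k\mu\big((B_k\setminus Z_k)\cap\{|\nabla w|>1\}\big)\le C(\lambda^{p-q}+\lambda^{-p}\delta)\,m .$$
*Here $C_\lambda$ depends only on $\lambda,p,q,K$.*

*Proof.* **Step 1: folding $w$.** Fix continuous piecewise linear functions $\psi_0,\psi_1:\mathbb R\to[0,1]$ such that

- $\psi_0=1$ on $[\frac12,4]$ and $\psi_0=0$ outside $(\frac14,8)$;
- $\psi_1=1$ on $[1,2]$ and $\psi_1=0$ outside $(\frac12,4)$.

Let $\phi_0(t)=\operatorname{dist}(t,8\mathbb Z)$ and $\phi_1(t)=\min(1,\operatorname{dist}(t,4\mathbb Z))$. Thus $\phi_0$ has slope $\pm1$ off $4\mathbb Z$, and $\phi_1$ vanishes at the corners of $\phi_0$.

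Fix $a\in\{0,2\}$. Put $\rho_k=2^k/\lambda$, $W_k=2^{-k}w+a$, and
$$z_k=2^k\psi_0(2^{-k}b)\,\phi_0(W_k),\qquad\chi_k=\psi_1(2^{-k}b)\,\phi_1(W_k).$$
Both functions belong to $\mathcal F_b$. Each point lies in at most five of the sets $U_k=\{2^{k-2}<b<2^{k+3}\}$, and
$$0\le z_k\le4\lambda\rho_k,\qquad|\nabla z_k|+2^k|\nabla\chi_k|\le CG1_{U_k}.$$
Lemma 3.1 gives
$$\sum_k\|\nabla R_{\rho_k}z_k\|_p^p\le C\lambda^{p-q}m. \tag{4.2}$$

Let $\sigma_k=\phi_0'(W_k)$, with $\sigma_k=0$ where $W_k\in4\mathbb Z$. On $\{\chi_k>0\}$ we have $|\sigma_k|=1$ and $\nabla z_k=\sigma_k\nabla w$.

The function $\phi_0'\phi_1$ is continuous and piecewise linear, with derivative $\phi_0'\phi_1'$. So for $v\in\mathcal F_b$ we have $\sigma_k\chi_kv\in\mathcal F_b$ and $\nabla(\sigma_k\chi_kv)=\sigma_k\nabla(\chi_kv)$. Since $\nabla(\chi_kv)=0$ on $\{\chi_k=0\}$, it follows that
$$\mathcal E(z_k,\chi_kv)=\mathcal E(w,\sigma_k\chi_kv)=\int h_k\chi_kv,\qquad h_k:=\sigma_k1_{U_k}Lw. \tag{4.3}$$

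**Step 2: the source term.** Let $h_k'=h_k1_{\{b|Lw|\le1\}}$ and $h_k''=h_k-h_k'$. Since $2^k\le4b$ on $U_k$, (4.1) gives
$$|h_k'|\le4\cdot2^{-k},\qquad\sum_k\|2^kh_k'\|_p^p+\sum_k\|2^kh_k''\|_1\le C\delta m .$$
Put $v_k=\rho_k^2R_{\rho_k}h_k'$. Then $|v_k|\le4\lambda^{-2}2^k$, and by (2.3),
$$\sum_k\|\nabla v_k\|_p^p\le C\lambda^{-p}\delta m. \tag{4.4}$$

**Step 3: the remainder.** Let $y_k=z_k-R_{\rho_k}z_k-v_k$. Then $|y_k|\le s_k:=8\lambda^{-2}2^k$. By (2.1) and (4.3),
$$\mathcal E_{\rho_k}(y_k,\chi_kv)=\int h_k''\chi_kv\qquad(v\in\mathcal F_b).$$
So Lemma 3.2 applies. By (2.4), the corresponding quantities $Q_k$ satisfy
$$\sum_kQ_k\le C\lambda^{-2}\sum_k\Big(\int_{U_k}\Psi(G/\lambda)+\|2^kh_k''\|_1\Big)\le C\lambda^{-2-q}m .$$
Take $\tau=\lambda^{2p+4}$ and $Z_k^a=B_k\cap\{\chi_k=1,\ |y_k|>\tau s_k\}$. Since $2^k\le\rho_k$, (3.3) and (3.2) give
$$\sum_k\operatorname{cap}_{2^k}(Z_k^a)\le C_\lambda m,\qquad\sum_k\int_{(B_k\cap\{\chi_k=1\})\setminus Z_k^a}|\nabla y_k|^2\le C\lambda^{p-q}m. \tag{4.5}$$

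On $\{\chi_k=1\}$ we have
$$|\nabla w|=|\nabla z_k|\le|\nabla R_{\rho_k}z_k|+|\nabla v_k|+|\nabla y_k| .$$
Chebyshev's inequality, with (4.2), (4.4) and (4.5), yields
$$\sum_k\mu\big((B_k\setminus Z_k^a)\cap\{\chi_k=1,\ |\nabla w|>1\}\big)\le C(\lambda^{p-q}+\lambda^{-p}\delta)m .$$
At each point of $B_k$ we have $\chi_k=1$ for at least one of the two values of $a$. So we may take $Z_k=Z_k^0\cup Z_k^2$. Its capacity is at most twice the sum of the two capacities, as one sees by adding the absolute values of admissible functions. ∎

**Lemma 4.3.** *For any measurable sets $Z_k\subset B_k$ and any integer $n\geq1$,*
$$\sum_k\mu\big(Z_k\cap\{|\nabla b|>1\}\big)\le\frac{Cm}n+C4^n\delta^2\sum_k\operatorname{cap}_{2^k}(Z_k).$$

*Proof.* Let $D_j=\{b\le2^{j-1},\ |\nabla R_{2^j}b|>\frac12\}$. We claim that
$$\sum_{j\in\mathbb Z}\mu(D_j)\le Cm. \tag{4.6}$$
Write $R_{2^j}b=R_{2^j}\min(b,2^j)+e_j$, where $e_j=R_{2^j}(b-2^j)_+$.

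For the first term, let $b_l=\min(b,2^l)-\min(b,2^{l-1})$. Then $\sum_l|\nabla b_l|=|\nabla b|$, and $\min(b,2^j)=\sum_{i\geq0}b_{j-i}$ in $\mathcal F$. For fixed $i$, apply Lemma 3.1 with $z_j=b_{j-i}$, $\rho_j=2^j$ and $\lambda=2^{-i}$. Summing over $i$ by Minkowski's inequality,
$$\Big(\sum_j\|\nabla R_{2^j}\min(b,2^j)\|_p^p\Big)^{1/p}\le C\sum_{i\geq0}2^{-i(1-q/p)}m^{1/p}\le Cm^{1/p}.$$

For the second term, let $\rho=2^j$ and $\chi=\min(1,(2-2b/\rho)_+)$. Since $\chi\,(b-\rho)_+=0$, (2.1) gives $\mathcal E_\rho(e_j,\chi v)=0$ for all $v\in\mathcal F_b$. On $\{\chi>0\}=\{b<\rho\}$, Lemma 3.3 gives
$$0\le e_j\le R_\rho b\le b+3\rho\delta\le4\rho .$$
By (3.2) with $s=4\rho$ and $\tau=1$, and then (2.4),
$$\sum_j\int_{\{b\le2^{j-1}\}}|\nabla e_j|^2\le C\sum_j\int_{B_{j-1}}\Psi(2|\nabla b|)\le Cm .$$
Chebyshev's inequality now gives (4.6).

Let $2\le i\le n+1$. A point of $Z_k\cap\{|\nabla b|>1\}$ either lies in $D_{k+i}$ or satisfies $|\nabla(b-R_{2^{k+i}}b)|>\frac12$. By Lemma 3.3,
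$$\mu\big(Z_k\cap\{|\nabla b|>1\}\big)\le\mu(B_k\cap D_{k+i})+C4^n\delta^2\operatorname{cap}_{2^k}(Z_k).$$
Sum over $k$ and average over the $n$ values of $i$. The sets $B_k$ are disjoint, so
$$\sum_i\sum_k\mu(B_k\cap D_{k+i})=\sum_j\sum_i\mu(B_{j-i}\cap D_j)\le\sum_j\mu(D_j).$$
The lemma follows from (4.6). ∎

*Proof of Proposition 4.1.* Since $\nabla b=0$ on $\{b=0\}$, the two lemmas give
$$\mu\{|\nabla b|>1,\ |\nabla w|>1\}\le C\big(\lambda^{p-q}+n^{-1}+\lambda^{-p}\delta+C_\lambda4^n\delta^2\big)m .$$
Choose $\lambda$ small and $n$ large, and then choose $\delta$ small. ∎

## 5. The obstacle decomposition

We regularize $S^{-1}$ at both small and large scales. For $0<\varepsilon<1$ put
$$J=(\varepsilon+S)^{-1}-(\varepsilon^{-1}+S)^{-1},\qquad T=\nabla J .$$
By (2.2),
$$J=\int_0^\infty R_\rho\,\omega(\rho)\,d\rho,\qquad0\le\omega(\rho)\le\min(1,\ \varepsilon^{-2}\rho^2,\ \varepsilon^{-2}\rho^{-2}). \tag{5.1}$$
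We record four consequences.

- $J$ preserves positivity and is bounded on every $L^r$.
- $\|T\|_{2\to2}\le1$. Also $T$ is bounded on $L^q$, with a bound depending on $\varepsilon$, by (5.1) and (2.3) at the exponent $q$.
- $SJ=\varepsilon^{-1}(\varepsilon^{-1}+S)^{-1}-\varepsilon(\varepsilon+S)^{-1}$ has norm at most $2$ on $L^\infty$.
- $J$ is the inverse of $A=(1-\varepsilon^2)^{-1}\big(\varepsilon+(1+\varepsilon^2)S+\varepsilon L\big)$, whose domain is $D(L)$.

The form $\mathfrak a$ of $A$ is an equivalent inner product on $\mathcal F$. If $\phi$ is Lipschitz, piecewise linear and nondecreasing with $\phi(0)=0$, then
$$\mathfrak a(v,\phi(v))\geq\varepsilon\int v\phi(v)\qquad(v\in\mathcal F). \tag{5.2}$$
Indeed, $\mathcal E(v,\phi(v))\geq0$ by the chain rule. With $\Phi(s)=\int_0^s\phi$, convexity and Jensen's inequality give
$$\langle v-e^{-tS}v,\phi(v)\rangle\geq\int\Phi(v)-\int\Phi(e^{-tS}v)\geq0,$$
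so $\langle Sv,\phi(v)\rangle\geq0$ as well.

The next lemma is a version of the decomposition in [OSS, CJLL]. We include a proof for the operator $A$.

**Lemma 5.1.** *Let $0\le f\in L^1\cap L^\infty$ and $\theta>0$. There is a function $g$ such that, with $b=J(f-g)$,*
$$\min(f,\theta)\le g\le\theta,\qquad\|g\|_1\le\|f\|_1,\qquad b\geq0,\qquad g=\theta\ \text{ on }\{b>0\}.$$

*Proof.* Let $f_1=(f-\theta)_+$, $V=(\theta-f)_+$ and $\phi_n(s)=\min(1,ns_+)$. Let $\Phi_n(s)=\int_0^s\phi_n$. The functional
$$v\mapsto\tfrac12\mathfrak a(v,v)+\int V\Phi_n(v)-\int f_1v$$
is continuous, convex and coercive on $\mathcal F$. Its minimizer $b_n$ solves
$$Ab_n=f_1-h_n,\qquad h_n=V\phi_n(b_n)\in L^2 .$$
Testing with $\min(b_n,0)$ and using (5.2) gives $b_n\geq0$. Testing with $\phi_l(b_n)$ and letting $l\to\infty$ gives $\|h_n\|_1\le\|f_1\|_1$. Moreover $0\le h_n\le V\le\theta$ and $b_n\le Jf_1\in L^1$.

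Along a subsequence, $h_n\to h$ weakly in $L^2$, with $0\le h\le V$ and $\|h\|_1\le\|f_1\|_1$. Then $b_n\to b:=J(f_1-h)$ weakly in $\mathcal F$. The convergence is also weak in $L^1$, because $0\le b_n\le Jf_1$. In particular $b\ge0$. By the equation,
$$\int(V-h_n)b_n=\int(V-f_1)b_n+\mathfrak a(b_n,b_n),$$
and the same identity holds for $h$ and $b$. Weak lower semicontinuity and dominated convergence give
$$0\le\int(V-h)b\le\liminf_n\int V(1-\phi_n(b_n))b_n\le\lim_n\theta\int\min(Jf_1,1/n)=0 .$$
So $h=V$ on $\{b>0\}$. Take $g=\min(f,\theta)+h$. ∎

The following Hardy-type inequality verifies the last hypothesis in (4.1).

**Lemma 5.2.** *Let $g,b$ be as in Lemma 5.1 and let $w=Jg$. If $|\nabla b|$ has size $m$, then*
$$\int\Psi(b|Lw|)\le C\big(\theta^{p-1}\|f\|_1+\theta^2m\big).$$

*Proof.* By (5.1),
$$Lw=\int_0^\infty(g-R_\rho g)\,\omega(\rho)\,\frac{d\rho}{\rho^2}.$$
Let $B_k$ be as in Section 4 and put $\zeta_k=\min(1,2^{1-k}b)$. Then $\theta\zeta_k\le g\le\theta$ everywhere, with equality throughout on $B_k$. Hence
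$$0\le g-R_\rho g\le\theta(\zeta_k-R_\rho\zeta_k)\qquad\text{on }B_k .$$
For $t>0$ put $y_{k,t}=\zeta_k-R_{2^kt}\zeta_k$ and $Y_t=\sum_k1_{B_k}y_{k,t}$. Then $|y_{k,t}|\le1$, and the substitution $\rho=2^kt$ gives
$$b|Lw|\le2\theta\int_0^\infty Y_t\,\frac{dt}{t^2}\le2\theta\big(1_{\{b>0\}}+F\big),\qquad F:=\int_0^1Y_t\,\frac{dt}{t^2}. \tag{5.3}$$

Let $\chi_k=\min(1,(2^{1-k}b-1)_+)$, which equals $1$ on $B_k$. For $v\in\mathcal F_b$, $\nabla(\chi_kv)$ vanishes on $\{b\le2^{k-1}\}$, while $\nabla\zeta_k$ vanishes on the complement. By (2.1), $\mathcal E_{2^kt}(y_{k,t},\chi_kv)=0$. So (3.2), with $s=\tau=1$, and (2.4) give
$$\|Y_t\|_2^2\le C\sum_k\int_{B_{k-1}}\Psi(2t|\nabla b|)\le Ct^qm .$$
Since $q>2$,
$$\|F\|_2\le Cm^{1/2}\int_0^1t^{q/2-2}\,dt\le Cm^{1/2}.$$
Finally, $\Psi(s+t)\le(2s)^p+(2t)^2$ and $\theta\mu\{b>0\}\le\|g\|_1\le\|f\|_1$. The lemma follows from (5.3). ∎

## 6. Proof of Theorem 2.1

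For $0\le f\in L^1\cap L^\infty$ write $[f]=\|f\|_\infty^{q-1}\|f\|_1$. Let $N$ be the least constant such that
$$\Lambda^q\mu\{|Tf|>\Lambda\}\le N[f]$$
for all such $f$ and all $\Lambda>0$. It is finite, because $T$ is bounded on $L^q$ and $\|f\|_q^q\le[f]$. We show that $N\le C$, independently of $\varepsilon$. We may assume $N\geq1$.

**Choice of constants.** Since $q>2$, we can choose $\alpha\in(0,1)$ with $(1-\alpha)^{-q}<q-1$. The function
$$t\mapsto(1-t)^{q-1}+\alpha^{-q}t^q+(1-\alpha)^{-q}t$$
has value $1$ and negative derivative at $t=0$. So there are $t\in(0,1)$ and $\gamma\in(0,1-\alpha)$, depending only on $q$, such that
$$\beta:=\frac{(1-t)^{q-1}}{(1-\gamma)^q}+\frac{t^q}{\alpha^q}+\frac t{(1-\gamma-\alpha)^q}<1 .$$
Choose $\kappa>0$ with $\beta':=\beta+3^{q+1}\gamma^{-q}\kappa<1$. Let $\delta$ be given by Proposition 4.1.

**Decomposition.** Fix $f\neq0$ and $\Lambda$. By homogeneity we may assume $\Lambda=1/\gamma$. Put $\eta=\|f\|_\infty$ and apply Lemma 5.1 with $\theta=(1-t)\eta$. Set
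$$w=Jg,\qquad f_1=(f-\theta)_+,\qquad f_2=g-\min(f,\theta).$$
Then $w\in D(L)$, $b\in\mathcal F_b$, and
$$Tf=\nabla w+\nabla b,\qquad\nabla w=Tg,\qquad\nabla b=Tf_1-Tf_2 .$$
We have $0\le f_1\le tf$, $0\le f_2\le\eta$ and $\|f_2\|_1\le\|f_1\|_1$. Therefore
$$[g]\le(1-t)^{q-1}[f],\qquad[f_1]\le t^q[f],\qquad[f_2]\le t[f]. \tag{6.1}$$

In particular, $|\nabla b|+|\nabla w|$ has size $m:=3^{q+1}N[f]$. Also $\|Sb\|_\infty\le2\|f-g\|_\infty\le2\eta$. Since $[f]\le m$, Lemma 5.2 gives
$$\int\Psi(b|Lw|)\le C(\eta^{p-q}+\eta^2)m .$$
So there is $\eta_0>0$, depending only on $p,q,K$, such that (4.1) holds whenever $\eta\le\eta_0$.

**The case $\eta\le\eta_0$.** By Proposition 4.1, outside a set of measure at most $\kappa m$, one of $|\nabla b|$ and $|\nabla w|$ is at most $1=\gamma\Lambda$. At such a point, $|Tf|>\Lambda$ forces one of the inequalities
$$|Tg|>(1-\gamma)\Lambda,\qquad|Tf_1|>\alpha\Lambda,\qquad|Tf_2|>(1-\gamma-\alpha)\Lambda .$$
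By the definition of $N$ and (6.1),
$$\Lambda^q\mu\{|Tf|>\Lambda\}\le\beta N[f]+\gamma^{-q}\kappa m=\beta'N[f].$$

**The case $\eta>\eta_0$.** The $L^2$ bound gives
$$\Lambda^q\mu\{|Tf|>\Lambda\}\le\Lambda^{q-2}\eta\|f\|_1\le(\gamma\eta_0)^{2-q}[f].$$

Together, the two cases give $N\le\max(\beta'N,(\gamma\eta_0)^{2-q})$. Since $N<\infty$ and $\beta'<1$, we conclude that $N\le(\gamma\eta_0)^{2-q}$.

**Conclusion.** Taking $f$ to be an indicator function, we see that $T$ is of restricted weak type $(q,q)$, uniformly in $\varepsilon$. This holds for every $q\in(2,p)$. By the Stein–Weiss form of the Marcinkiewicz interpolation theorem [SW], $T$ is bounded on $L^q$ for every $q\in(2,p)$, with norm at most $C(p,q,K)$.

For $f\in L^2\cap L^q$ we have $Tf\to\mathcal Rf$ in $L^2$ as $\varepsilon\to0$. Fatou's lemma gives $\|\mathcal Rf\|_q\le C\|f\|_q$. This proves Theorem 2.1 and Theorem A. ∎

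## 7. Graphs: proof of Theorem B

We always have $\|df\|_r\le2\|f\|_r$. With $z=\rho^2/(1+\rho^2)$, put
$$r_\rho=(1+\rho^2\Delta)^{-1}=(1-z)\sum_{n\geq0}z^nP^n=\int_0^\infty e^{-s}e^{-s\rho^2\Delta}\,ds .$$
Since $\sum_nz^n(n+1)^{-1/2}\le C(1-z)^{-1/2}$, either hypothesis of Theorem B implies
$$\|dr_\rho f\|_p\le C\rho^{-1}\|f\|_p\qquad(\rho>0). \tag{7.1}$$
We use only (7.1). By interpolation with $L^2$ we may assume $p<\infty$. Writing $f=r_\rho(f+\rho^2\Delta f)$, we get
$$\|df\|_p\le C\big(\rho^{-1}\|f\|_p+\rho\|\Delta f\|_p\big). \tag{7.2}$$

**The cable system.** For each ordered pair $(x,y)$ with $x\sim y$, attach a unit interval from $x$ to $y$, with measure $\frac12c_{xy}\,ds$. Call the resulting space $X$. Let $\mathcal F$ consist of the continuous functions $u$ that are absolutely continuous on each interval and satisfy $u,u'\in L^2$. With $\nabla u=u'$, this is a local Dirichlet space. Let $L$, $S$ and $R_\rho$ be its operators.

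Let $\iota f$ be the piecewise linear extension to $X$ of a function $f$ on $\Gamma$. Computing on each interval gives
$$\|\iota f\|_r\simeq\|f\|_r,\qquad\|(\iota f)'\|_r=\|df\|_r,\qquad2\iota^*\iota=I-\tfrac13\Delta .$$

Let $u\in D(L)$ and $f=u|_\Gamma$. Then $f\in L^2(\Gamma)$. On each interval, $u-\iota f$ vanishes at both ends and has second derivative $-Lu$. Also $\langle\Delta f,h\rangle=\mathcal E(u,\iota h)=\langle Lu,\iota h\rangle$ for $h\in L^2(\Gamma)$. Hence
$$\Delta f=\iota^*Lu,\qquad\|\Delta f\|_r+\|u-\iota f\|_r+\|(u-\iota f)'\|_r\le C\|Lu\|_r. \tag{7.3}$$

**From $\Gamma$ to $X$.** For $\rho\geq1$, (7.2) and (7.3) give
$$\|u'\|_p\le C\big(\rho^{-1}\|u\|_p+\rho\|Lu\|_p\big).$$
For $\rho\le1$ the same bound is the usual interpolation inequality on each unit interval. Applied to $u=R_\rho h$, it gives (2.3). By Theorem 2.1, $(R_q)$ holds on $X$.

**From $X$ to $\Gamma$.** Let $h\in L^2(\Gamma)\cap L^q(\Gamma)$, $u=R_\rho\iota h$ and $f=u|_\Gamma$. Write $O$ for any term whose $L^q$ norm is at most $C\rho^{-2}\|h\|_q$. Then $Lu=O$. By (7.3), $\Delta f=O$, $u=\iota f+O$ and $u'=(\iota f)'+O$.

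Applying $2\iota^*$ to $u+\rho^2Lu=\iota h$ gives
$$(1+2\rho^2\Delta)f=h-\tfrac13\Delta h+O .$$
Since $\Delta r_{\sqrt2\rho}h=O$, we get $f=r_{\sqrt2\rho}h+O$. Thus, for all $\rho>0$,
$$\|(R_\rho\iota h-\iota r_{\sqrt2\rho}h)'\|_q\le C\rho^{-2}\|h\|_q .$$
For $0<\varepsilon<1$, integrate this against
$$\tfrac2\pi\big[(1+\varepsilon^2\rho^2)^{-1}-(1+\rho^2)^{-1}\big],$$
a weight between $0$ and $\min(1,\rho^2)$. Write $S_\Gamma=(2\Delta)^{1/2}$. By (2.2) and $(R_q)$ on $X$,
$$\big\|d\big[(\varepsilon+S_\Gamma)^{-1}-(1+S_\Gamma)^{-1}\big]h\big\|_q\le C\big\|S\big[(\varepsilon+S)^{-1}-(1+S)^{-1}\big]\iota h\big\|_q+C\|h\|_q\le C\|h\|_q .$$
Since $d(1+S_\Gamma)^{-1}$ is bounded on $L^q$, it follows that $\|d(\varepsilon+S_\Gamma)^{-1}h\|_q\le C\|h\|_q$.

The operator $S_\Gamma$ is bounded on $L^q$, because the binomial series of $(I-P)^{1/2}$ converges absolutely. Take $h=(\varepsilon+S_\Gamma)v$ with $v$ finitely supported, and let $\varepsilon\to0$. This gives $\|dv\|_q\le C\|\Delta^{1/2}v\|_q$. Density completes the proof. ∎

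## 8. Consequences and sharpness

### Proof of Corollary C

Analyticity gives (1)⇒(2) and (3)⇒(2). Theorem A gives (2)⇒(1). Under (2), inequality (2.3) yields
$$\|\nabla u\|_p\le K(\rho^{-1}\|u\|_p+\rho\|Lu\|_p),$$
and optimizing in $\rho$ gives (3). The implications (1)⇒(4)⇒(2) hold for each fixed $p$ on every complete manifold [CO].

By [CJLL], $(R_p)$ holds for $1<p\le2$, and hence for all $1<p<p_0$. The identity $\langle Su,f\rangle=\int\nabla u\cdot\mathcal Rf$ then gives $\|Su\|_p\le C\|\nabla u\|_p$ for $p_0'<p<\infty$. ∎

### Proof of Corollary D

By the semigroup property, $\|\nabla e^{-tL}\|_{p\to p}\le K\max(1,t^{-1/2})$ for all $t>0$. Let $\widetilde L$ be the Dirichlet Laplacian of $M\times(0,\pi)$. Then $e^{-t\widetilde L}=e^{-tL}\otimes H_t$, where $H_t$ is the Dirichlet heat semigroup of $(0,\pi)$.

We have $\|H_t\|_{p\to p}\le Ce^{-t}$ and $\|\partial_yH_t\|_{p\to p}\le Ct^{-1/2}$. So $\widetilde L$ satisfies $(G_p)$ for all $t>0$. Apply Theorem A to the function $u(x)\sin y$, and use $\widetilde L^{1/2}(u\otimes\sin)=((1+L)^{1/2}u)\otimes\sin$. ∎

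### Proof of Corollary E

The vertices are the pairs $(\eta,x)$, where $x\in\mathbb Z$ and $\eta:\mathbb Z\to\{0,1\}$ is finitely supported. We join $(\eta,x)$ to $(\eta',x+1)$, with weight $1$, when $\eta=\eta'$ outside $\{x,x+1\}$. We prove (7.1) for $p=\infty$. We may assume $\rho\geq1$ and $|f|\le1$.

Run simple random walk on $\mathbb Z$ from $x$ for an independent random number of steps, equal to $n$ with probability $(1-z)z^n$. Let $k_x(I,y)$ be the probability that its range is the interval $I$ and its endpoint is $y$. Let $f_I$ be the average of $f$ over the lamps in $I$. After at least one step, the lamps in the range are independent and uniform. Therefore
$$\Big|r_\rho f(\eta,x)-\sum_{I,y}k_x(I,y)f_I(\eta,y)\Big|\le2(1-z)\le2\rho^{-2}.$$

Let $\pi_\ell=\sum_yk_0([0,\ell],y)$ and $\Pi=\sum_{\ell\geq0}\pi_\ell$. Thus $\Pi$ is the probability that the walk from $0$ does not visit $-1$. The generating function of the hitting time gives $\Pi=1-e^{-s}$, where $s>0$ and $\cosh s=1/z=1+\rho^{-2}$. Hence $\Pi\le\sqrt2/\rho$.

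Let $I=[a,a+\ell]$ with $\ell\geq1$, and let $x\in I$. The strong Markov property at the first visit to an endpoint of $I$ gives
$$k_x(I,y)=\varphi_\ell(x-a)\,k_a(I,y)+\varphi_\ell(a+\ell-x)\,k_{a+\ell}(I,y),\qquad\varphi_\ell(j)=\frac{\sinh(s(\ell-j))}{\sinh(s\ell)} .$$
The function $\varphi_\ell$ decreases from $1$ to $0$ on $[0,\ell]$. So the sum over the $\ell$ intervals of length $\ell$ containing $\{0,1\}$ telescopes, and
$$\sum_{I\supset\{0,1\}}\sum_y|k_0(I,y)-k_1(I,y)|\le2\sum_\ell\pi_\ell\le2\Pi .$$

By translation it suffices to compare neighbours $(\eta,0)$ and $(\eta',1)$. For them, $f_I(\eta,\cdot)=f_I(\eta',\cdot)$ whenever $I\supset\{0,1\}$. The remaining intervals have total mass $\Pi$ under each of $k_0$ and $k_1$. Hence $\|dr_\rho f\|_\infty\le4\Pi+4\rho^{-2}\le C/\rho$. This is (7.1), and Section 7 applies. ∎

### Proof of Proposition F

Take $X=\mathbb R$ with $d\mu=\varrho\,dx$ and $\varrho(x)=(1+x^2)^{(p-1)/2}$, so that $Lu=-\varrho^{-1}(\varrho u')'$. This models a manifold with two ends of dimension $p$. The failure of $(R_p)$ in such examples is known [CCH, HS]. We prove both assertions directly.

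**$(G_p)$ holds.** By analyticity it suffices to show, for all $\rho>0$,
$$\|u'\|_p\le CE,\qquad E:=\rho^{-1}\|u\|_p+\rho\|Lu\|_p .$$
Let $I$ be an interval of length $\rho$ on which $\varrho$ varies by a bounded factor. By the mean value theorem, $|u'|\le C\rho^{-2}\int_I|u|\,dx$ at some point of $I$. Integrating $(\varrho u')'=-\varrho Lu$ from that point gives
$$\sup_I|u'|\le C\int_I(\rho^{-2}|u|+|Lu|)\,dx .$$
Take $p$-th powers and sum over such intervals. This settles the case $\rho\le1$, and the region $|x|\geq\rho$ when $\rho>1$.

Now let $\rho>1$. Since $\mu([-|x|,|x|])^{1-1/p}\le C\varrho(x)$, Hölder's inequality gives
$$|u'(x)-u'(0)/\varrho(x)|\le C\|Lu\|_p\qquad(x\in\mathbb R). \tag{8.1}$$
Choose $x_\pm\in\pm[\rho,2\rho]$ with $|u(x_\pm)|\le C\rho^{-1}\|u\|_p$. Integrating (8.1) from $x_-$ to $x_+$ gives $|u'(0)|\le CE$. We also have $1/\varrho\in L^p(\mu)$ and $\mu([-\rho,\rho])^{1/p}\le C\rho$. So (8.1) yields $\|u'1_{[-\rho,\rho]}\|_p\le CE$.

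**$(R_p)$ fails.** The function $h(x)=\int_0^xds/\varrho(s)$ is bounded and harmonic. Let $\psi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put $u_j(x)=h(x)\psi(2^{-j}x)$ for $j\geq1$. Then $|u_j|\le C$, $|Lu_j|\le C4^{-j}$, and the support of $u_j$ has measure at most $C2^{jp}$.

Formula (2.2) gives $\|Su\|_r^2\le C\|u\|_r\|Lu\|_r$ for $1\le r\le\infty$. Hence
$$\|Su_j\|_\infty\le C_12^{-j},\qquad\|Su_j\|_1\le C2^{j(p-1)} .$$
Let $U=\sum_{j=1}^nu_j$. Then $|SU|\le C_1$. For $i\geq0$ the terms with $j>i$ contribute at most $C_12^{-i}$ to $|SU|$, so
$$\mu\{|SU|>2C_12^{-i}\}\le C2^i\,2^{(p-1)\min(i,n)} .$$
Multiplying by $2^{-ip}$ and summing over $i$ gives $\|SU\|_p^p\le Cn$. On the other hand, $U'=nh'$ on $[-1,1]$, so $\|U'\|_p\geq cn$. Letting $n\to\infty$ shows that $(R_p)$ fails. ∎
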